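\documentclass[12pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[a4paper,margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{claim}[thm]{Claim}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\ee}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sm}{\mathsf{m}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\sumstar}{\sideset{}{^*}\sum}
\DeclareMathOperator{\var}{Var}
\DeclareMathOperator{\gap}{gap}
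\DeclareMathOperator{\diam}{diam}

\begin{document}

\title[Expansion of the FA$1$f spectral gap]{The spectral gap of the Fredrickson-Andersen one spin facilitated model beyond the leading order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the spectral gap of the Fredrickson-Andersen one spin facilitated model on $\zz^d$ when the density $q$ of empty sites is small. In dimension $3$ and higher the gap is of order $q^2$, by results of Cancrini, Martinelli, Roberto and Toninelli and of Shapira. We expand it up to an error $o(q^3)$. In dimension $3$ the expansion contains terms of order $q^{5/2}$ and $q^3\log q$, whose coefficients are explicit functions of a scattering length, as in the formulas of Lee, Huang and Yang and of Wu for the dilute Bose gas. We also find the corrections to the leading order in dimensions $1$ and $2$.
\end{abstract}

\maketitle

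\section{Introduction and results}

This note continues the analysis, carried out in \cite{CMRT} and \cite{Sh}, of the spectral gap of the Fredrickson-Andersen one spin facilitated model (FA$1$f) at low temperature. Its aim is to go past the leading order in every dimension. Background on kinetically constrained models can be found in \cite{CMRT,HT}.

Each site of $\zz^d$ is either empty or occupied. A site with an empty neighbor is updated at rate $1$, becoming empty with probability $q$ and occupied with probability $1-q$. All other sites are frozen. The generator $\mathcal L$ of this process is self-adjoint with respect to the product measure $\mu$ under which a site is empty with probability $q$.

By \cite[Theorem 6.4]{CMRT}, as $q\to0$ and up to multiplicative constants, $\gap(\mathcal L)$ equals $q^3$ for $d=1$, lies between $q^2/\log(1/q)$ and $q^2$ for $d=2$, and is at least $q^2$ for $d\ge3$. The matching bound $\gap(\mathcal L)\le Cq^2$ for $d\ge3$ is \cite[Theorem 1.1]{Sh}.

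Our expansions are written in terms of a capacity. Let $\sB=\{x\in\zz^d:\norm x_1\le1\}$, and let $\cS$ be the set of pairs of neighbors $(y,z)$ with $\norm y_1=1$ and $\norm z_1=2$. Give conductance $c_e=2/3$ to the edges in $\cS$ and $c_e=1$ to all other edges. For $M\ge0$ set
\begin{equation}\label{eq:kappa}
Q(u)=\sum_ec_e(\nabla_eu)^2,\qquad
\kappa(M)=\inf\Big\{Q(u)+M\sum_xu(x)^2:\ u\in\ell^2(\zz^d),\ u|_{\sB}=1\Big\}.
\end{equation}
The first theorem sharpens \cite[Theorem 1.1]{Sh} to an expansion with error $o(q^3)$.

\begin{thm}\label{thm:high}
Let $d\ge3$ and $\kappa_d=\kappa(0)$, and for $d=3$ let $a=\kappa_3/4\pi$. There exists $b_d\in\rr$ such that, as $q\to0$,
\begin{alignat*}{2}
\gap(\mathcal L)&=2\pi aq^2\Big(1+\sqrt{2\pi a^3q}-2\Big(\frac{4\pi}3-\sqrt3\Big)a^3q\log\frac1q+b_3q+o(q)\Big)\qquad&d=3,\\
\gap(\mathcal L)&=\frac{\kappa_4}2q^2\Big(1+\frac{\kappa_4^2}{32\pi^2}\,q\log\frac1q+b_4q+o(q)\Big)&d=4,\\
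\gap(\mathcal L)&=\frac{\kappa_d}2q^2\big(1+b_dq+o(q)\big)&d\ge5.
\end{alignat*}
\end{thm}

In dimension $2$, the scaling $q^2/\log(1/q)$ was conjectured in \cite[Remark 1.4]{Sh}. The second theorem implies this scaling and gives three corrections to it.

\begin{thm}\label{thm:two}
Let $d=2$. The limit $b_2=\lim_{M\to0}\big(4\pi/\kappa(M)+\log(M/2\pi)\big)$ exists, and as $q\to0$
\[
\frac{2\pi q^2}{\gap(\mathcal L)}=\log\frac1q+\log\log\frac1q+b_2+\frac{\log\log(1/q)+O(1)}{\log(1/q)}.
\]
\end{thm}

In dimension $1$ the gap is governed by the motion of a front, and the first two coefficients are rational.

\begin{thm}\label{thm:one}
Let $d=1$. As $q\to0$,
\[
\gap(\mathcal L)=\frac{q^3}4+\frac{7q^4}{16}+o(q^4).
\]
\end{thm}

\begin{rem}
The expansion for $d=3$ has the same form as that of the ground state energy of a Bose gas with density $q$ and scattering length $a$. There, the square root correction is due to Lee, Huang and Yang \cite{LHY}. The logarithmic one, which carries the same factor $4\pi/3-\sqrt3$, is due to Wu \cite{Wu}, to Hugenholtz and Pines, and to Sawada. See \cite{FS,BOSS} for rigorous results, which we do not use.

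All terms of Theorem \ref{thm:high} that are larger than $q^3$ depend only on $\kappa_d$. The constant $b_d$, $d\ge3$, involves a variational problem for three particles on the lattice (Section \ref{sec:constant}). We do not evaluate it, and we do not prove that the expansions continue to all orders.
\end{rem}

\begin{rem}
The proofs start by expanding a function in centered monomials. This turns the gap into the bottom of the spectrum of a finite system of particles, each of which resamples all of its neighbors at rate $1$. The analogous fact for the biased annihilating branching process is its self-duality, see \cite{SL,MST}. Related mappings are used in \cite{JMS} to predict the critical exponents of FA$1$f, and positivity properties of centered monomials for FA$1$f are studied in \cite{GM}.

For small $q$ the particles behave like branching and coalescing random walks (cf.\ \cite{HMT}). They jump to each neighbor at rate about $q/2$, and two particles at distance $2$ merge at rate about $2q/3$ per common neighbor. This is the origin of the conductances in \eqref{eq:kappa}. Our test function for three particles is a lattice version of the ansatz of \cite{STM}.
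\end{rem}

\section{Notation}

\begin{itemize}
\item We set $p=1-q$ and $\theta=q/p$. Neighbors are denoted $x\sim y$, and $N_x$ is the set of neighbors of $x$.
\item For functions on a graph, $\ip\cdot\cdot$ and $\norm\cdot$ refer to the counting measure, $\norm{\nabla h}^2$ is a sum over unoriented edges, and $\ip h{-\Delta h}=\norm{\nabla h}^2$. A quadratic form written with two arguments is the associated bilinear form.
\item For $\eta\in\{0,1\}^{\zz^d}$, $\eta(x)=0$ means that $x$ is empty, and $c_x(\eta)$ is the indicator that $x$ has an empty neighbor. The gap is the infimum of $\mathcal D(f)/\var(f)$ over non-constant local functions, where $\mathcal D(f)=\sum_x\mu(c_x\var_xf)$.
\item $A$ and $B$ are finite non-empty subsets of $\zz^d$, and $\sum^*$ is a sum over their classes modulo translation. A point of $A$ is \emph{isolated} if it has no neighbor in $A$, and $A$ is \emph{independent} if all its points are isolated. We abbreviate $A\cup\{y\}$ and $A\setminus\{y\}$ to $A\cup y$ and $A\setminus y$.
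\item For a translation invariant function $\psi$ of $A$, and $x\in A$, let $\partial_x\psi(A)=\psi(A)-\psi(A\setminus N_x)$, and
\[
W_n(\psi)=\sumstar_{|A|=n}\psi(A)^2,\qquad J_n(\psi)=\sumstar_{|A|=n}\sum_{x\in A}\partial_x\psi(A)^2.
\]
\item $\cH$ is the space of such functions for which every $W_n$ is finite, and $W_n=0$ for large $n$. Those that vanish on singletons form the subspace $\cH_0$.
\item We set $\cW=\sum_n\theta^{n-1}W_n$, $\cJ=\sum_n\theta^{n-1}J_n$ and $\cE=\cJ+\cJ'$, where
\[
\cJ'(\psi)=\frac12\sumstar_A\theta^{|A|-1}\sum_{\substack{x\in A\\ \text{not isolated}}}\ \sum_{\emptyset\ne S\subseteq N_x}\theta^{|S|}\big(\psi(A)-\psi((A\setminus N_x)\cup S)\big)^2.
\]
\end{itemize}
The letter $C$ stands for a positive constant depending only on $d$, whose value may change. We always take $q$ small.

Each difference in $\cJ'$ is a difference of two values of $\partial_x\psi$, so
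\begin{equation}\label{eq:Jprime}
0\le\cJ'\le C\theta\cJ.
\end{equation}
We will also use that, when $x\sim y$ both belong to $A$,
\begin{equation}\label{eq:delete}
\psi(A)-\psi(A\setminus y)=\partial_x\psi(A)-\partial_x\psi(A\setminus y).
\end{equation}
The following lemma connects these forms with FA$1$f.

\begin{lem}\label{lem:dual}
In any dimension, $\gap(\mathcal L)=p^{2d}\Lambda$, where $\Lambda=\inf_{0\ne\psi\in\cH}\cE(\psi)/\cW(\psi)$.
\end{lem}

\begin{proof}
The functions $H_A(\eta)=\prod_{x\in A}\big(1-\frac{1-\eta(x)}q\big)$ are orthogonal, with $\mu(H_A^2)=\theta^{-|A|}$. Write a centered local function as $f=\sum_A\theta^{|A|}g(A)H_A$, so that $\var f=\sum_A\theta^{|A|}g(A)^2$. If $f_x$ is the part of this expansion with $A\ni x$, then $\mu(c_x\var_xf)=\mu(f_x^2)-\mu((1-c_x)f_x^2)$. The event $\{c_x=0\}$ has probability $p^{2d}$, and on it $H_S=1$ for all $S\subseteq N_x$. Hence, summing over sets $B\ni x$ disjoint from $N_x$ and over possibly empty $S,S'\subseteq N_x$,
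\begin{align*}
\mu(c_x\var_xf)&=\sum_B\theta^{|B|}\Big[\sum_S\theta^{|S|}g(B\cup S)^2-p^{2d}\Big(\sum_S\theta^{|S|}g(B\cup S)\Big)^2\Big]\\
&=\frac{p^{2d}}2\sum_B\sum_{S,S'}\theta^{|B|+|S|+|S'|}\big(g(B\cup S)-g(B\cup S')\big)^2,
\end{align*}
where we used $\sum_S\theta^{|S|}=p^{-2d}$. The terms in which $S$ or $S'$ is empty correspond to $\cJ$, and the others to $\cJ'$.

Given $g$, let $\psi(A)=(\sum_zg(A+z)^2)^{1/2}$. Then $\var f=\theta\cW(\psi)$, and $\mathcal D(f)\ge\theta p^{2d}\cE(\psi)$ by the triangle inequality in $\ell^2$. Conversely, let $\psi$ be supported on finitely many classes, and let $g$ be its restriction to subsets of a large cube. Then $\mathcal D(f)/\var f$ tends to $p^{2d}\cE(\psi)/\cW(\psi)$ as the cube grows. Such $\psi$ suffice, since $\cE$ is a bounded form on functions supported on sets of bounded cardinality.
\end{proof}

\section{Proof of Theorems \ref{thm:high} and \ref{thm:two}}

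In this section $d\ge2$. We first show that on $\cH_0$ the quotient $\cE/\cW$ exceeds the expected value of $\Lambda$ by a constant factor. A single approximate eigenfunction then bounds $\Lambda$ from both sides, and the rest of the section is devoted to its construction.

\subsection{Two particles}

We write $\hat h(k)=\sum_xh(x)e^{-ik\cdot x}$. Integrals over momenta are taken on $[-\pi,\pi]^d$ unless stated otherwise, and $dk$ includes the factor $(2\pi)^{-d}$. Let
\[
\varepsilon(k)=2\sum_{i=1}^d(1-\cos k_i),\qquad[k]=\varepsilon(k)+M,
\]
and let $G_M$ be the Green function of $-\Delta+M$. The heat kernel at the origin is $(4\pi t)^{-d/2}(1+O(1/t))$ for large $t$. Taking its Laplace transform gives, as $M\to0$ and with a constant $c$ depending on $d$,
\begin{equation}\label{eq:green}
G_M(0)=\int\frac{dk}{[k]}=\begin{cases}
\frac1{4\pi}\log\frac1M+c+O(M\log\frac1M)&d=2,\\
G_0(0)-\frac1{4\pi}\sqrt M+cM+o(M)&d=3,\\
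G_0(0)-\frac1{16\pi^2}M\log\frac1M+cM+o(M)&d=4,\\
G_0(0)+cM+o(M)&d\ge5.
\end{cases}
\end{equation}

For $M>0$ the minimizer in \eqref{eq:kappa} is $u(x)=u_M(x)=\ee_xe^{-MT}$, where $T$ is the hitting time of $\sB$ for the walk with jump rates $c_e$. It is even, takes values in $[0,1]$, and increases to a limit $u_0$ as $M\downarrow0$. It satisfies
\begin{equation}\label{eq:EL}
Q(u,h)+M\ip uh=\ip\rho h\qquad\text{for all }h\in\ell^2(\zz^d),
\end{equation}
with $\rho\ge0$ supported on $\sB$. Taking for $h$ the function $u$ and the indicator of $\sB$,
\begin{equation}\label{eq:flux}
\kappa(M)=\sum_{r\in\sB}\rho(r)=M|\sB|+\frac23\sum_{(y,z)\in\cS}(1-u(z)).
\end{equation}
Let $\sigma=(-\Delta+M)u$. By \eqref{eq:EL},
\begin{equation}\label{eq:sigma}
\ip\sigma h=\ip\rho h+\frac13\sum_{(y,z)\in\cS}(u(z)-1)(h(z)-h(y)).
\end{equation}
Thus $\sigma$ is even, is supported on $\{\norm x_1\le2\}$, and satisfies $\sum|\sigma|\le2\kappa(M)$. In particular,
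\begin{equation}\label{eq:uhat}
\hat u(k)=\hat\sigma(k)/[k],\qquad\hat\sigma(k)=\kappa(M)(1+O(|k|^2)).
\end{equation}

\begin{prop}\label{prop:kappa}
There is a constant $r_d$ such that $1/\kappa(M)=G_M(0)-r_d+O(MG_M(0))$ as $M\to0$. For $d\ge3$ the error has the form $cM+o(M)$.
\end{prop}

\begin{proof}
By \eqref{eq:EL} and \eqref{eq:flux}, $\kappa(M)-\kappa(M')=(M-M')\ip{u_M}{u_{M'}}$, so $\kappa'(M)=\norm{u}^2$. Therefore
\[
\frac{d}{dM}\Big(\frac1{\kappa(M)}-G_M(0)\Big)=\int\frac{1-\hat\sigma(k)^2/\kappa(M)^2}{[k]^2}\,dk.
\]
The integrand is $O(1/[k])$ by \eqref{eq:uhat}. For $d\ge3$ the integral has a limit as $M\to0$, by dominated convergence. It remains to integrate in $M$.
\end{proof}

For small $q$ the equation
\begin{equation}\label{eq:M}
M=\theta\kappa(M)/2
\end{equation}
has a positive solution tending to $0$ with $q$. From now on $M$ is this solution and $\kappa=\kappa(M)$. So $\kappa\sim4\pi/\log(1/\theta)$ for $d=2$, and $\kappa\to\kappa_d>0$ for $d\ge3$. Set
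\[
\lambda_0=\theta M=\frac{\theta^2\kappa}2,\qquad
\delta=\begin{cases}\kappa^2&d=2,\\ \theta&d\ge3,\end{cases}\qquad
\Gamma=\begin{cases}2(\frac{4\pi}3-\sqrt3)a^3\log\frac1\theta&d=3,\\0&d\ne3.\end{cases}
\]
Our first goal is the estimate
\begin{equation}\label{eq:goal}
\Lambda=\lambda_0\big(1-\theta\Gamma+O(\delta)\big).
\end{equation}
Errors will be measured by $\omega=\sqrt\delta/\theta$ and $\alpha=(\kappa\delta/\theta)^{1/2}$. For $d\ge3$, $\omega=\theta^{-1/2}$ and $\alpha$ is of order $1$. In all dimensions $d\ge2$,
\begin{equation}\label{eq:sizes}
\kappa G_M(0)\le C,\qquad\norm u^2\le C\kappa^2\int\frac{dk}{[k]^2}\le C\omega,\qquad C^{-1}\le\alpha^2=\theta\kappa\omega^2\le C\omega.
\end{equation}

\subsection{Functions vanishing on singletons}

For $\psi\in\cH$ and a set $A$, define
\[
h_A(y)=h_A^\psi(y)=\begin{cases}\psi(A)&y\in A+\sB,\\ \psi(A\cup y)&\text{otherwise}.\end{cases}
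\]
Let $K_A=3$ if the points of $A$ are at mutual distances at least $4$, and $K_A=4d$ otherwise.

\begin{claim}\label{claim:h}
For all $n\ge1$,
\[
\sumstar_{|A|=n}\frac{\norm{\nabla h_A}^2}{K_A}\le(1+\sqrt\theta)J_{n+2}(\psi)+C\theta^{-1/2}(J_n+J_{n+1})(\psi).
\]
\end{claim}

\begin{proof}
Let $h'_A(y)=\psi((A\cup y)\setminus N_y)$. It agrees with $h_A$ outside $A+\sB$. On $A+\sB$ we have $h_A'(y)-h_A(y)=\psi(A\cup y)-\psi(A)-\partial_y\psi(A\cup y)$, so by \eqref{eq:delete}, $\sum^*_{|A|=n}\norm{h_A-h'_A}^2\le C(J_n+J_{n+1})$.

For an edge $\{y,y'\}$ and $B=A\cup\{y,y'\}$,
\[
h'_A(y)-h'_A(y')=\partial_{y'}\psi(B)-\partial_y\psi(B).
\]
The edges that meet $A$ therefore contribute at most $C(J_n+J_{n+1})$ to $\sum^*\norm{\nabla h'_A}^2$. For the other edges, $|B|=n+2$, and $A$ is determined by $B$ and the edge.

The sum of $(\partial_{y'}\psi(B)-\partial_y\psi(B))^2$ over the edges inside $B$ is at most $\sum_{x\in B}\partial_x\psi(B)^2$ times the largest Laplacian eigenvalue of the graph induced on $B$. This eigenvalue is at most $4d$. If $K_A=3$, the components of $B$ have at most three points, and it is at most $3$. So these edges contribute at most $J_{n+2}$ to $\sum^*\norm{\nabla h_A'}^2/K_A$. We conclude using $(s+t)^2\le(1+\sqrt\theta)s^2+(1+\theta^{-1/2})t^2$.
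\end{proof}

\begin{prop}\label{prop:coercive}
Every $\psi\in\cH_0$ satisfies $\cJ(\psi)\ge\frac54\lambda_0\cW(\psi)$.
\end{prop}

\begin{proof}
Let $R=\lfloor\theta^{-1/d}/\log(1/\theta)\rfloor$ and $m=\theta/\log^2(1/\theta)$. We have $\sum^*_{|A|=n}\norm{h_A}^2\le Cn(W_n+W_{n+1})$ and $\theta m=o(\lambda_0)$, so Claim \ref{claim:h} gives
\begin{equation}\label{eq:sumh}
\sumstar_A\frac{\theta^{|A|+1}}{K_A}\Big(\norm{\nabla h_A}^2+\frac m{|A|}\norm{h_A}^2\Big)\le(1+o(1))\cJ(\psi)+o(\lambda_0)\cW(\psi).
\end{equation}
Call a point of $A$ \emph{crowded} if another point of $A$ lies within distance $R$. Call $A$ \emph{bad} if at least $|A|/8d$ of its points are crowded, and \emph{good} otherwise.

We first show that bad sets carry little weight. Tile $\zz^d$ by cubes of side $R$, and enlarge by a factor $3$ those that meet $A$. The effective resistance between two points of such a cube is at most $C\log R$, and $h_A=\psi(A)$ on $A$. Hence
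\[
\sum_{y:\operatorname{dist}(y,A)\le R}h_A(y)^2\le CR^d\big(|A|\psi(A)^2+\log R\,\norm{\nabla h_A}^2\big).
\]
Sum this over the classes with $|A|=n$. By \eqref{eq:delete}, we may replace $h_A(y)$ by $\psi(A\cup y)$ on the left at the cost of a factor $2$ and a term $C(J_n+J_{n+1})$. Each set of $n+1$ points is then counted once for each of its crowded points. Multiplying by $\theta^n/(n+1)$, summing over $n$ and using Claim \ref{claim:h},
\begin{equation}\label{eq:bad}
\sumstar_{A\text{ bad}}\theta^{|A|-1}\psi(A)^2\le CR^d\Big(\theta\cW(\psi)+\frac{\log R}\theta\cJ(\psi)\Big)=o(1)\Big(\cW(\psi)+\frac{\cJ(\psi)}{\lambda_0}\Big).
\end{equation}

Now let $A$ be good, with $|A|=n\ge2$, and let $k\ge n/2$ be the number of its uncrowded points. Let $\nu$ be the average, over these points $x$, of the uniform probability measure on $N_x$. By the Cauchy-Schwarz inequality,
\[
\psi(A)^2=\ip\nu{h_A}^2\le\ip\nu{G_{m/n}*\nu}\Big(\norm{\nabla h_A}^2+\frac mn\norm{h_A}^2\Big).
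\]
We claim that, uniformly in $A$,
\begin{equation}\label{eq:nu}
\ip\nu{G_{m/n}*\nu}\le\frac1\kappa\Big(\frac1k+o(1)\Big).
\end{equation}

For $d\ge3$, bound $G_{m/n}$ by $G_0$. Pairs of distinct points contribute $O(R^{2-d})$. The uniform measure on $N_0$ is the normalized equilibrium measure of $\sB$ for unit conductances. Its energy is the inverse of the corresponding capacity, hence at most $1/\kappa_d$. This proves \eqref{eq:nu}.

For $d=2$, the diagonal terms contribute at most $G_{m/n}(0)/k\le(1+o(1))/(k\kappa)+C$. For the others, use $G_s(x)\le C\log(2+1/(s|x|^2))$, which follows from the bound $C/(t+|x|^2)$ on the heat kernel. The $j$-th nearest uncrowded point to a given one is at distance at least $R\sqrt j/C$. These terms thus contribute at most
\[
\frac Ck\sum_{j=1}^k\log\Big(2+\frac n{jmR^2}\Big)\le C\log\log\frac1\theta=o(1/\kappa),
\]
and \eqref{eq:nu} holds again.

If $n\le8d$ no point is crowded, so $K_A=3$ and $k\ge2$. If $n>8d$, then $k\ge4d\ge K_A$. In both cases $K_A/k\le3/2$, so the term of $A$ in \eqref{eq:sumh} is at least
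\[
\big(\tfrac23-o(1)\big)\kappa\theta^{|A|+1}\psi(A)^2=\big(\tfrac43-o(1)\big)\lambda_0\theta^{|A|-1}\psi(A)^2.
\]
Together with \eqref{eq:bad} this gives $\cJ(\psi)\ge(\frac43-o(1))\lambda_0\cW(\psi)$.
\end{proof}

The proposition will be used through a variant of Temple's inequality.

\begin{lem}\label{lem:temple}
Let $0\le\lambda\le\frac{25}{24}\lambda_0$, and let $\phi\in\cH$ equal $1$ on singletons. Assume that
\[
|(\cE-\lambda\cW)(\phi)|\le t\qquad\text{and}\qquad(\cE-\lambda\cW)(\phi,\psi)^2\le t\cJ(\psi)\quad\text{for all }\psi\in\cH_0.
\]
Then $|\Lambda-\lambda|\le7t$.
\end{lem}

\begin{proof}
Since $\cW(\phi)\ge1$, we have $\Lambda\le\lambda+t$. For $\psi\in\cH_0$, Proposition \ref{prop:coercive} gives $(\cE-\lambda\cW)(\psi)\ge\cJ(\psi)/6\ge0$, and so
\[
(\cE-\lambda\cW)(\phi+\psi)\ge-t-2\sqrt{t\cJ(\psi)}+\cJ(\psi)/6\ge-7t\ge-7t\,\cW(\phi+\psi).
\]
Every element of $\cH\setminus\cH_0$ is a multiple of some $\phi+\psi$.
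\end{proof}

\subsection{Three particles}

Let $Y_n$ be $(\zz^d)^n$ modulo simultaneous translations, with an edge for each move of one coordinate to a neighboring site. For a function $F$ on $Y_3$ we write $F_r(w)=F(w,0,r)$. Let $F\in\ell^2(Y_3)$ solve
\begin{equation}\label{eq:F}
(-\Delta+4M)F(x_1,x_2,x_3)=\sum_{(i,j,l)}\sigma(x_j-x_l)\,u(x_i-x_l),
\end{equation}
where the sum runs over the six permutations of $(1,2,3)$. The function $F$ is symmetric. When two particles are close it is approximately a product, and we denote the error by
\[
V_r=F_r-u(r)u,\qquad\norm r_1\le2.
\]

\begin{prop}\label{prop:F}
The following estimates hold.
\begin{enumerate}
\item $\norm F\le C\omega$, $\norm{\nabla F}^2\le C\omega$, $\sup_{r\in\zz^d}\norm{F_r}^2\le C\omega$, and $\sup|F|\le C$.
\item For $\norm r_1\le2$, $\norm{V_r}\le C\alpha$ and $\ip u{V_r}=\Gamma+O(\delta/\theta)$.
\item If $d\ge3$, then as $q\to0$ the function $F$ converges pointwise, $\nabla u$ and $V_r$ converge in $\ell^2$, and $\ip u{V_r}-\Gamma$ converges.
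\end{enumerate}
\end{prop}

\begin{proof}
Let $P$ and $k$ be the variables dual to $w$ and $r$, and $(k_1,k_2,k_3)=(P,-P-k,k)$. Then
\[
\hat F=\frac1\Omega\sum_{i\ne j}\hat u(k_i)\hat\sigma(k_j),\qquad\Omega(P,k)=\varepsilon(P)+\varepsilon(k)+\varepsilon(P+k)+4M.
\]
Since $\Omega$ is of order $[k_i]+[k_j]$ for any $i\ne j$, we have $|\hat F|\le C\kappa^2\sum_{i\ne j}[k_i]^{-1}([k_i]+[k_j])^{-1}$. The bounds on $\norm F$, $\norm{\nabla F}$ and $\sup|F|$ now follow from \eqref{eq:sizes}. Next, let
\[
S(P)=\int\frac{dk}{[k]([P]+[k])}\le\begin{cases}C[P]^{-1}\log(2[P]/M)&d=2,\\ C/|P|&d\ge3.\end{cases}
\]
In both cases $\kappa^4\int S^2\le C\alpha^2$. Since $|\widehat{F_r}(P)|\le\int|\hat F|\,dk\le C\kappa/[P]+C\kappa^2S(P)$ for every $r$, part (1) is proved.

For part (2), shift $k$ by $-P/2$ in the terms with $i=1$, and exchange $k_2$ and $k_3$ in the terms with $i=2$. The function $\tilde\Omega(P,k)=\Omega(P,k-P/2)$ is even in $k$, is of order $[P]+[k]$, and satisfies
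\begin{equation}\label{eq:Omega}
\tilde\Omega-2[k]=\tfrac32|P|^2+2M+O\big(|P|^2(|P|^2+|k|^2)\big).
\end{equation}
We obtain
\begin{align}
\widehat{V_r}(P)={}&\hat u(P)\sum_s2\sigma(s)\int\cos(k\cdot(r-s))\Big(\frac{e^{-iP\cdot r/2}\cos(P\cdot s/2)}{\tilde\Omega}-\frac1{2[k]}\Big)dk\label{eq:Vhat}\\
&+\int\big(e^{ik\cdot r}+e^{-i(P+k)\cdot r}\big)\frac{\hat u(k)(\hat\sigma(P)+\hat\sigma(P+k))}\Omega\,dk.\nonumber
\end{align}
The numerator $e^{-iP\cdot r/2}\cos(P\cdot s/2)$ is $1+O(|P|)$. So by \eqref{eq:Omega} and \eqref{eq:sizes},
\[
|\widehat{V_r}(P)|\le C\kappa|P|/[P]+C\kappa^2S(P),
\]
whence $\norm{V_r}\le C\alpha$. For $d=2$ this gives $|\ip u{V_r}|\le C\alpha\sqrt\omega=C\delta/\theta$, as required.

Assume now $d\ge3$. Since $\sigma$ converges, the convergence of $F$, $\nabla u$ and $V_r$ follows from the bounds above by dominated convergence. Insert \eqref{eq:Vhat} in $\ip u{V_r}=\int\hat u\operatorname{Re}\widehat{V_r}\,dP$. Replace all cosines by $1$ and $\hat\sigma$ by $\kappa$. The integrand of the resulting double integral is $\kappa^3I_M$, where
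\[
I_M(P,k)=-\frac{\tilde\Omega-2[k]}{[P]^2[k]\tilde\Omega}+\frac4{[P][k]\Omega},\qquad|I_M|\le\frac C{|P|^2|k|^2(|P|^2+|k|^2)}.
\]
Each replacement is a factor $1+O(|P|^2+|k|^2)$, and the integrand changes by $O(|P|^{-2}|k|^{-2})$. This is integrable, so $\ip u{V_r}-\kappa^3\iint I_M$ converges. For $d\ge4$ the bound on $I_M$ is itself integrable, and we are done.

For $d=3$, let $\bar I_M$ be obtained from $I_M$ by replacing $\varepsilon$ with $|\cdot|^2$. By \eqref{eq:Omega}, $I_M-\bar I_M=O(|P|^{-2}|k|^{-2})$, so its integral converges too. By scaling, $\iint\bar I_M$ is the integral of $\bar I_1$ over $M^{-1/2}[-\pi,\pi]^6$. The function $\bar I_1$ is bounded, and
\[
|\bar I_1-\bar I_0|\le C\,\frac{(1+|P|^2)^{-1}+(1+|k|^2)^{-1}}{|P|^2|k|^2(|P|^2+|k|^2)}
\]
is integrable outside the unit ball of $\rr^6$. Finally, $\bar I_0$ is homogeneous of degree $-6$ and integrable on the unit sphere. It follows that $\iint I_M-c\log M^{-1/2}$ converges, where $c\log T$ is the integral of $\bar I_0$ over $\{1\le|(P,k)|\le T\}$. By homogeneity, this is also its integral over $\{1\le|P|\le T\}\times\rr^3$.

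With $m=\sqrt3|P|/2$, we have
\[
\int_{\rr^3}\Big(\frac1{|k|^2+m^2}-\frac1{|k|^2}\Big)dk=-\frac m{4\pi},\qquad
\int_{\rr^3}\frac{dk}{|k|^2(|k+\frac P2|^2+m^2)}=\frac{\arctan(|P|/2m)}{2\pi|P|},
\]
and the last expression equals $1/(12|P|)$. So $\int_{\rr^3}\bar I_0\,dk=(\frac16-\frac{\sqrt3}{8\pi})|P|^{-3}$, and $c=\frac1{2\pi^2}(\frac16-\frac{\sqrt3}{8\pi})$. Since $\kappa=4\pi a+O(\sqrt\theta)$ and $M/\theta\to2\pi a$, the difference $\kappa^3c\log M^{-1/2}-\Gamma$ converges.
\end{proof}

\subsection{The test function}

Say that $\phi$ is \emph{relaxed} at a non-independent set $A$ if $\sum_{x\in A}\partial_x\phi(A)=0$. This means that $\phi(A)$ is the average of $\phi(A\setminus N_x)$ over the non-isolated points $x\in A$. The term of $A$ in $J_{|A|}(\phi,\psi)$ then depends on $\psi$ only through the differences $\psi(A\setminus N_x)-\psi(A\setminus N_{x'})$, with $x,x'$ non-isolated.

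Two cases will be important. If the only non-isolated points of $A$ are $y\sim y'$, we say that $A$ is of \emph{type 1}, and its term equals
\begin{equation}\label{eq:T1}
\tfrac12\big(\phi(A\setminus y)-\phi(A\setminus y')\big)\big(\psi(A\setminus y)-\psi(A\setminus y')\big).
\end{equation}
If the non-isolated points form a path $x\sim y\sim z$, we say that $A$ is of \emph{type 2}, and its term equals
\begin{equation}\label{eq:T2}
\tfrac23\big(\phi(A\setminus y)-\phi(A\setminus\{x,z\})\big)\big(\psi(A\setminus y)-\psi(A\setminus\{x,z\})\big).
\end{equation}

The \emph{lift} of $\psi$ to $Y_n$ is the function $(x_1,\dots,x_n)\mapsto\psi(\{x_1,\dots,x_n\})$, and $D_n(\psi)$ is the squared norm of its gradient. The lifts of $\phi$ and $\psi$ to $Y_3$ are denoted $\Phi$ and $\Psi$. Note that $\Psi_0(w)=\psi(\{0,w\})$.

\begin{claim}\label{claim:D}
For $n=2,3,4$, $D_n(\psi)\le C(J_2+\dots+J_{n+1})(\psi)$. If $\psi$ is relaxed at all non-independent sets of $n+1$ points, then $J_{n+1}(\psi)\le CD_n(\psi)$.
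\end{claim}

\begin{proof}
The gradients of the lift are the differences of $\psi$ between two sets of at most $n$ points which differ by the deletion of a non-isolated point, or by the jump of a point to a neighboring site. A jump is an insertion followed by a deletion, so \eqref{eq:delete} gives the first bound.

For the second, let $|A|=n+1$, and let $x\sim y$ and $x'\sim y'$ be points of $A$. It suffices to join $A\setminus N_x$ to $A\setminus N_{x'}$ by boundedly many such steps through proper subsets of $A$. Deletions lead from $A\setminus y$ to $A\setminus N_x$, and from $A\setminus y'$ to $A\setminus N_{x'}$. If $y\sim y'$, the sets $A\setminus y$ and $A\setminus y'$ differ by a jump. Otherwise they are equal, or one deletion leads from each to $A\setminus\{y,y'\}$.
\end{proof}

Fix an even function $v$ on $\zz^d$ such that
\begin{equation}\label{eq:v}
v|_{\sB}=1,\qquad\norm{\nabla v}^2\le C\kappa,\qquad\norm v^2\le\theta^{-1/2}.
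\end{equation}
For $d\ge3$ the indicator of $\sB$ will do. For $d=2$ take $v(x)=\big(1-5\log(\norm x_1\vee1)/\log(1/\theta)\big)_+$.

\begin{defn}\label{def:phi}
The test function $\phi$ is given on independent sets of at most four points by
\begin{gather*}
\phi(\{x\})=1,\qquad\phi(\{x,y\})=u(x-y),\qquad\phi(\{x,y,z\})=F(x,y,z),\\
\phi(A)=\frac12\sum_{x\in A}\sum_{y\in A\setminus x}v(x-y)\phi(A\setminus y)\qquad\text{for }|A|=4.
\end{gather*}
It is relaxed at all non-independent sets of at most five points, and vanishes on all remaining sets.
\end{defn}

In particular $\phi=1$ on adjacent pairs, so $\Phi_0=u$ and $J_2(\phi)=0$. The classes of triples of type 1 correspond to the edges disjoint from $\sB$, and each class of type 2 corresponds to two edges of $\cS$. So by \eqref{eq:T1} and \eqref{eq:T2},
\begin{equation}\label{eq:J3}
J_3(\phi,\psi)=\tfrac12Q(u,\tilde\Psi_0),
\end{equation}
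where $\tilde\Psi_0$ equals $\psi(\{0\})$ on $\sB$ and $\Psi_0$ elsewhere.

\begin{prop}\label{prop:size}
The function $\phi$ satisfies
\[
\norm\Phi\le C\omega,\qquad\sup_r\norm{\Phi_r}^2+\norm{\nabla\Phi}^2+J_4(\phi)\le C\omega,\qquad J_5(\phi)\le C\kappa\omega^2.
\]
Moreover, $W_4(\phi)+W_5(\phi)+\sum_{n\ge6}J_n(\phi)\le C\theta^{-1/2}\omega^2$.
\end{prop}

\begin{proof}
$\Phi$ agrees with $F$ unless two coordinates are at distance at most $1$, and there it is an average of values of $u$. The first two bounds thus follow from \eqref{eq:sizes}, Proposition \ref{prop:F} and Claim \ref{claim:D}. By the definition of $\phi$, the quantities in the last bound are at most $C\norm v^2\norm\Phi^2$.

By Claim \ref{claim:D}, it remains to bound $D_4(\phi)$. For $x\in Y_4$ let $x^{(j)}$ be $x$ with its $j$-th coordinate removed, and set $U(x)=\frac12\sum_{i\ne j}v(x_i-x_j)\Phi(x^{(j)})$. Then
\[
\norm{\nabla U}^2\le C\big(\norm{\nabla v}^2\norm\Phi^2+\norm v^2\norm{\nabla\Phi}^2\big)\le C(\kappa\omega^2+\theta^{-1/2}\omega).
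\]
The lift of $\phi$ agrees with $U$ except where $\norm{x_i-x_j}_1\le1$ for some $i\ne j$. On this set $v(x_i-x_j)=1$. So by \eqref{eq:delete}, the sum of the terms $(i,j)$ and $(j,i)$ of $U$ differs there from the lift by a function of squared norm at most $C(J_3+J_4)(\phi)\le C\omega$. Each other term has squared norm at most $C\norm v^2\sup_r\norm{\Phi_r}^2$ on this set. Since $\theta^{-1/2}\le C\kappa\omega$, we obtain $D_4(\phi)\le C\kappa\omega^2$.
\end{proof}

The next proposition is the main computation.

\begin{prop}\label{prop:J4}
For all $\psi\in\cH$,
\[
J_4(\phi,\psi)=\frac\kappa2\ip u{\Psi_0}-\frac M3\ip F\Psi+\ip u{X\psi}+\ip\jmath{\nabla\Psi},
\]
where $X$ is linear, $\norm{X\psi}^2\le C(J_2+J_3)(\psi)$, and $\jmath$ is a function on the edges of $Y_3$ with $\norm\jmath\le C\alpha$. Moreover,
\begin{equation}\label{eq:self}
\ip u{X\phi}+\ip\jmath{\nabla\Phi}=-\frac\kappa2\Gamma+O(\alpha^2).
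\end{equation}
Neither $\jmath$ nor the error in \eqref{eq:self} depends on $v$. If $d\ge3$, then as $q\to0$ the former converges in $\ell^2$ and the latter has a limit.
\end{prop}

\begin{proof}
Call an edge of $Y_3$ \emph{inner} if the same two coordinates are within distance $1$ at both its ends, or if it belongs to a fixed, sufficiently large finite set. We write $\simeq$ for equality up to a term $\ip{\jmath'}{\nabla\Psi}$, where $\jmath'$ is supported on inner edges, has norm $O(\alpha)$, and converges in $\ell^2$ when $d\ge3$. Let $\tau_yh=h(\cdot-y)$.

A non-independent set $A$ of four points is of type 1, is of type 2, is connected, or consists of two separate adjacent pairs. There are finitely many connected classes. For two separate pairs, $\partial_x\phi(A)$ is a combination of gradients of $u$, and the sets $A\setminus N_x$ are joined by inner edges. So the last two kinds contribute $\simeq0$.

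Place one end of the path of a type 2 set at the origin, which can be done in two ways. By \eqref{eq:T2}, these sets contribute
\begin{equation}\label{eq:type2}
\simeq\frac13\sum_{(y,z)\in\cS}\big\langle(u(z)-1)u+V_z+u-\tau_yu,\ (\Psi_z-\Psi_y)+(\Psi_y-\tau_y\Psi_0)\big\rangle.
\end{equation}

By \eqref{eq:T1}, the sets of type 1 contribute $\frac1{12}\sum_e\nabla_eF\,\nabla_e\Psi$, where $e$ runs over the edges joining two independent triples. Any other edge is inner, or is one of the six permutations of an edge from $(w,0,y)$ to $(w,0,z)$ with $(y,z)\in\cS$. Since $F_r=u+V_r$ for $r\in\sB$, Proposition \ref{prop:F} shows that the sum over inner edges is $\simeq0$. The sum over all edges is given by \eqref{eq:F} and \eqref{eq:sigma}:
\[
\frac1{12}\ip{\nabla F}{\nabla\Psi}=-\frac M3\ip F\Psi+\frac12\sum_{r\in\sB}\rho(r)\ip u{\Psi_r}+\frac16\sum_{(y,z)\in\cS}(u(z)-1)\ip u{\Psi_z-\Psi_y}.
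\]
The contribution of type 1 is therefore
\begin{equation}\label{eq:type1}
\simeq\frac1{12}\ip{\nabla F}{\nabla\Psi}-\frac12\sum_{(y,z)\in\cS}\big\langle(u(z)-1)u+V_z-V_y,\ \Psi_z-\Psi_y\big\rangle.
\end{equation}

When \eqref{eq:type2} and \eqref{eq:type1} are added, the terms $(u(z)-1)\ip u{\Psi_z-\Psi_y}$ cancel, since $\frac13+\frac16-\frac12=0$. Also, $\Psi_y-\tau_y\Psi_0$ is a gradient along inner edges. Using \eqref{eq:flux},
\[
J_4(\phi,\psi)\simeq\frac\kappa2\ip u{\Psi_0}-\frac M3\ip F\Psi+\ip u{X\psi}+\sum_{(y,z)\in\cS}\ip{U_{yz}}{\Psi_z-\Psi_y},
\]
where $U_{yz}=\frac12V_y-\frac16V_z+\frac13(u-\tau_yu)$ and
\[
X\psi=\frac12\sum_{r\in\sB}\rho(r)(\Psi_r-\Psi_0)+\frac13\sum_{(y,z)\in\cS}(u(z)-1)(\Psi_y-\tau_y\Psi_0).
\]
The bound on $X\psi$ follows from \eqref{eq:delete}. Collecting the functions $U_{yz}$ and $\jmath'$ defines $\jmath$.

Now take $\psi=\phi$. Except at finitely many sites, $\Phi_r=\frac12(u+\tau_ru)$ for $r\in\sB$, and
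\[
\Phi_z-\Phi_y=(u(z)-1)u+V_z+\tfrac12(u-\tau_yu)\qquad\text{for }(y,z)\in\cS.
\]
So $\nabla\Phi$ has bounded norm on the inner edges. Since $\ip u{u-\tau_ru}=\frac12\norm{u-\tau_ru}^2=O(1)$, we get $\ip u{X\phi}=O(1)$, and by Proposition \ref{prop:F}, $\ip{U_{yz}}u=\Gamma/3+O(\delta/\theta)$. The left side of \eqref{eq:self} is thus
\[
\sum_{(y,z)\in\cS}(u(z)-1)\big(\Gamma/3+O(\delta/\theta)\big)+O(\alpha^2),
\]
and \eqref{eq:self} follows from \eqref{eq:flux}. For $d\ge3$, each error in this computation is a multiple of $M\Gamma$, of $\ip u{V_r}-\Gamma$, of a scalar product between sequences that converge in $\ell^2$, or of single values of $u$ and $F$, with convergent coefficients. Each of them has a limit by Proposition \ref{prop:F}(3).
\end{proof}

\subsection{The explicit terms}

We can now prove \eqref{eq:goal}. Note that $W_2(\phi,\psi)=\frac12(\ip u{\Psi_0}-\psi(\{0\}))$, and that by \eqref{eq:EL}, $Q(u,\tilde\Psi_0)=\kappa\psi(\{0\})-M\ip u{\tilde\Psi_0}$. Combine this with \eqref{eq:J3} and Proposition \ref{prop:J4}. The leading terms cancel by \eqref{eq:M}, and we are left with the identity
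\begin{align}
(\cE-\lambda_0\cW)(\phi,\psi)={}&\frac{\theta\lambda_0}2\Big(\psi(\{0\})+\sum_{r\in N_0}\partial_0\psi(\{0,r\})\Big)+\cJ'(\phi,\psi)\label{eq:master}\\
&+\theta^3\big(\ip u{X\psi}+\ip\jmath{\nabla\Psi}+T(\psi)\big),\nonumber
\end{align}
where
\[
T(\psi)=-\frac M3\ip F\Psi+\sum_{n\ge5}\theta^{n-4}J_n(\phi,\psi)-M\sum_{n\ge3}\theta^{n-3}W_n(\phi,\psi).
\]
Let $\lambda=\lambda_0(1-\theta\Gamma)$.

First take $\psi=\phi$. Proposition \ref{prop:size} gives $T(\phi)=O(\alpha^2)$, $\cW(\phi)=1+O(\sqrt\delta)$ and $\cJ(\phi)\le C\theta^2$. By \eqref{eq:Jprime}, $\cJ'(\phi)\le C\theta^3$. By \eqref{eq:self}, the right side of \eqref{eq:master} is $-\theta\lambda_0\Gamma+O(\theta^3\alpha^2)$. Hence
\[
(\cE-\lambda\cW)(\phi)=O(\theta^3\alpha^2).
\]

Next take $\psi\in\cH_0$ with $\cJ(\psi)\le\theta^3$. By Proposition \ref{prop:coercive} and Claim \ref{claim:D},
\begin{equation}\label{eq:psi}
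J_n(\psi)\le\theta^{4-n},\qquad\cW(\psi)\le2\theta/\kappa,\qquad\norm{\nabla\Psi}\le C,\qquad\norm\Psi^2\le C/(\theta\kappa).
\end{equation}
By \eqref{eq:Jprime} and the Cauchy-Schwarz inequality, the first line on the right of \eqref{eq:master} is $o(\theta^3)$, and so is $(\lambda-\lambda_0)\cW(\phi,\psi)$. Moreover $|\ip u{X\psi}|\le C\sqrt{\omega\theta}=o(1)$ and $|\ip\jmath{\nabla\Psi}|\le C\alpha$. By Proposition \ref{prop:size}, each of the three parts of $T(\psi)$ is $O(\omega\sqrt{\theta\kappa})=O(\alpha)$. Hence
\[
(\cE-\lambda\cW)(\phi,\psi)=O(\theta^3\alpha).
\]
By homogeneity in $\psi$, Lemma \ref{lem:temple} applies with $t=C\theta^3\alpha^2=O(\lambda_0\delta)$. This proves \eqref{eq:goal}.

\subsubsection{$d=2$}
The limit $b_2$ exists by \eqref{eq:green} and Proposition \ref{prop:kappa}. Let $L=4\pi/\kappa$, so that $M=2\pi\theta/L$. The same two results give
\[
L=\log(1/q)+\log L+b_2+O(q),
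\]
and therefore $\log L=\log\log\frac1q+(\log\log\frac1q+O(1))/\log\frac1q$. By \eqref{eq:goal} and Lemma \ref{lem:dual}, $2\pi q^2/\gap(\mathcal L)=L+O(1/L)$. This proves Theorem \ref{thm:two}.\qed

\subsubsection{$d\ge3$}
Solving \eqref{eq:M} by means of \eqref{eq:green} and Proposition \ref{prop:kappa}, we find a constant $c$ such that
\begin{equation}\label{eq:lambda0}
\frac{2\lambda_0}{\kappa_d\theta^2}=\frac\kappa{\kappa_d}=1+c\theta+o(\theta)+\begin{cases}\sqrt{2\pi a^3\theta}&d=3,\\ \frac{\kappa_4^2}{32\pi^2}\theta\log\frac1\theta&d=4,\\0&d\ge5.\end{cases}
\end{equation}
With \eqref{eq:goal}, this gives Theorem \ref{thm:high} with $O(q)$ in place of $b_dq+o(q)$.

\subsection{The term of order $q^3$}\label{sec:constant}

Let $d\ge3$, and keep $\lambda=\lambda_0(1-\theta\Gamma)$. In view of \eqref{eq:lambda0}, it remains to show that $(\Lambda-\lambda)/\theta^3$ converges.

Fix $\xi\in(0,1)$. Since $\nabla u_M\to\nabla u_0$ in $\ell^2$, we may choose in \eqref{eq:v} a finitely supported $v$, independent of $q$, with $Q(v-u_0)\le\xi^2$. Below, $o(\cdot)$ refers to $q\to0$ at fixed $\xi$. The constants $C$ and those in $O(\xi)$ do not depend on $\xi$.

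\begin{claim}\label{claim:T}
$T(\psi)=O(\xi)+o(1)$ for $\psi=\phi$, and uniformly for $\psi\in\cH_0$ with $\cJ(\psi)\le\theta^3$.
\end{claim}

\begin{proof}
Call a family of numbers \emph{negligible} if the sum of their squares is $O(\theta^{-1/2})$, with a constant that may depend on $v$. By Proposition \ref{prop:size}, \eqref{eq:psi} and Claim \ref{claim:h},
\[
\norm\Psi^2+J_5(\psi)+\sumstar_{|A|=3}\norm{\nabla h^\psi_A}^2\le C/\theta,
\]
and the same holds for $\phi$. So in the bilinear sums below, a negligible change in one factor costs $o(1/\theta)$. The gradients $\nabla\Phi$ and $\nabla\Psi$ are negligible. So are the values of $F$ and $\Phi$ on \emph{tight} triples, meaning those with two coordinates within a large fixed distance, depending on $v$.

Consider the term of a non-independent set $B$ of five points in $J_5(\phi,\psi)$. If $B$ has at most two components, $\partial_x\phi(B)$ is a combination of values of $\Phi$ on tight triples. If $B$ consists of two separate adjacent pairs and an isolated point, it is a combination of gradients of $\Phi$. Both families are negligible.

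All remaining sets are of type 1 or 2, and can be written as $B=A\cup e$, with $A$ an independent triple and $e$ an edge. For type 1 there is one such representation, and \eqref{eq:T1} equals $\frac12\nabla_eh_A^\phi\nabla_eh_A^\psi$. For type 2 there are two, and \eqref{eq:T2} is the sum over both of $\frac13\nabla_eh_A^\phi\nabla_eh_A^\psi$, up to changing the two factors by gradients of $\Phi$ and $\Psi$.

For $y\notin A+\sB$, Definition \ref{def:phi} reads
\[
h_A^\phi(y)=\sum_{x\in A}v(y-x)\frac{\phi(A)+\phi((A\setminus x)\cup y)}2+\frac12\sum_{x\ne x'\in A}v(x-x')\phi((A\setminus x')\cup y).
\]
The first sum differs negligibly from $\phi(A)\sum_{x\in A}v(y-x)$. Unless $A$ is tight, the latter expression also equals $h^\phi_A$ on $A+\sB$, and the second sum vanishes. For tight $A$, the gradient in $y$ of the second sum is negligible, as are all these values for $y$ near $A$. We may thus replace $\nabla h_A^\phi$ by $\phi(A)\sum_{x\in A}\nabla\tau_xv$. After this replacement tight triples contribute $o(1/\theta)$ whatever their weights, so
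\[
J_5(\phi,\psi)=\frac12\sumstar_{\substack{|A|=3\\ \text{independent}}}\phi(A)\sum_{x\in A}Q(v,\tau_{-x}h_A^\psi)+o(1/\theta).
\]
Letting $M\to0$ in \eqref{eq:EL} gives $Q(u_0,\tau_{-x}h_A^\psi)=\kappa_d\psi(A)$. Replacing $v$ by $u_0$ costs $O(\xi/\theta)$. Therefore
\[
\theta J_5(\phi,\psi)=\frac M2\ip F\Psi+O(\xi)+o(1),\qquad MW_3(\phi,\psi)=\frac M6\ip F\Psi+o(1).
\]
The terms of $T$ involving $J_n$ with $n\ge6$ or $W_n$ with $n\ge4$ are $o(1)$ by Proposition \ref{prop:size}. The claim follows since $-\frac13+\frac12-\frac16=0$.
\end{proof}

The terms of $\cJ'(\phi)$ with weight $\theta^2$ vanish. Those with weight $\theta^3$ only involve non-independent sets of at most three points, and give a fixed bounded quadratic form in $\nabla u$. The others add up to $O(\theta^4\omega)$, by the argument for \eqref{eq:Jprime} and Proposition \ref{prop:size}. So $\cJ'(\phi)/\theta^3$ converges.

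Let $\jmath_0=\lim\jmath$. By \eqref{eq:master}, Proposition \ref{prop:J4} and Claim \ref{claim:T}, there is a constant $\beta$, independent of $\xi$, such that
\begin{equation}\label{eq:limits}
\begin{aligned}
\theta^{-3}(\cE-\lambda\cW)(\phi)&=\beta+O(\xi)+o(1),\\
\theta^{-3}(\cE-\lambda\cW)(\phi,\psi)&=\ip{\jmath_0}{\nabla\Psi}+O(\xi)+o(1),
\end{aligned}
\end{equation}
the second uniformly for $\psi\in\cH_0$ with $\cJ(\psi)\le\theta^3$.

We remove the term $\ip{\jmath_0}{\nabla\Psi}$ by a local correction. Let $\mathcal G$ consist of the functions that are non-zero on finitely many classes of independent triples, are relaxed at non-independent sets of four points, and vanish on all other sets. Define
\[
\beta'=\inf_{\psi\in\mathcal G}\big(J_4(\psi)+2\ip{\jmath_0}{\nabla\Psi}\big).
\]
On $\mathcal G$ we have $J_2=J_3=0$, so $J_4$ is comparable with $D_3$ by Claim \ref{claim:D}. Thus $\beta'$ is finite, and if $\psi_0\in\mathcal G$ is within $\xi^2$ of the infimum, then $J_4(\psi_0)\le C$. Since $\psi_0$ is relaxed, there is $\jmath_1\in\ell^2$, independent of $q$, such that
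\[
\ip{\jmath_0}{\nabla\Psi}+J_4(\psi_0,\psi)=\ip{\jmath_1}{\nabla\Psi}\qquad\text{for all }\psi\in\cH.
\]
Comparing $\psi_0$ with $\psi_0+s\psi$ for $s\in\rr$ shows that
\begin{equation}\label{eq:almostmin}
|\ip{\jmath_1}{\nabla\Psi}|\le\xi J_4(\psi)^{1/2}\le C\xi\norm{\nabla\Psi}\qquad\text{for }\psi\in\mathcal G.
\end{equation}

Now let $\psi\in\cH_0$ with $\cJ(\psi)\le\theta^3$. Let $\chi$ be the function on $Y_3$ that equals $1$ on triples of diameter at most $L$, vanishes when the diameter is at least $2L$, and is linear in the diameter in between. Hardy's inequality on $Y_3\cong\zz^{2d}$ states that $\sum\Psi^2/(1+\diam)^2\le C\norm{\nabla\Psi}^2$. It gives $\norm{\nabla(\chi\Psi)}\le C$ uniformly in $L$.

We split $\Psi$ into three parts. The part $(1-\chi)\Psi$ contributes at most $\xi$ to $\ip{\jmath_1}{\nabla\Psi}$ for a large fixed $L$, because $\jmath_1\in\ell^2$. The restriction of $\chi\Psi$ to triples with two coordinates within distance $1$ consists of finitely many values. They are all $o(1)$, by Claim \ref{claim:D} and \eqref{eq:delete}, since $\psi(\{0\})=0$ and $(J_2+J_3)(\psi)\le2\theta$. What remains is the lift of an element of $\mathcal G$, to which \eqref{eq:almostmin} applies. Altogether, $\ip{\jmath_1}{\nabla\Psi}=O(\xi)+o(1)$.

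Since $\psi_0$ is fixed and finitely supported, \eqref{eq:Jprime} and \eqref{eq:psi} give
\[
(\cE-\lambda\cW)(\psi_0,\psi)=\theta^3J_4(\psi_0,\psi)+o(\theta^3).
\]
Also $\cJ(\psi_0)\le C\theta^3$, so this estimate and \eqref{eq:limits} apply to $\psi=\psi_0$ as well. Set $\phi'=\phi+\psi_0$ and $\lambda'=\lambda+(\beta+\beta')\theta^3$. Using $\cW(\phi')=1+o(1)$ and $\cW(\phi',\psi)=o(1)$, we conclude that
\[
(\cE-\lambda'\cW)(\phi')\qquad\text{and}\qquad(\cE-\lambda'\cW)(\phi',\psi)
\]
are both $\theta^3(O(\xi)+o(1))$. By Lemma \ref{lem:temple}, so is $\Lambda-\lambda'$. Since $\xi$ is arbitrary, $(\Lambda-\lambda)/\theta^3\to\beta+\beta'$. Theorem \ref{thm:high} now follows from \eqref{eq:lambda0} and Lemma \ref{lem:dual}.\qed

\section{Proof of Theorem \ref{thm:one}}

Here $d=1$. Since $p^2\theta^3=q^3/p$, by Lemma \ref{lem:dual} we need to show that
\begin{equation}\label{eq:onegoal}
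\Lambda=\frac{\theta^3}4\Big(1+\frac34q+o(q)\Big).
\end{equation}
We say that a set \emph{ends with} a word in $0$ and $1$ if its indicator function, read from the left up to the maximal point, ends with that word. Let $\mathcal A$ be the family of sets that end with $01$, singletons included. For $A\in\mathcal A$ with $\max A=x$, define
\begin{gather*}
A^-=A\cup\{x-1\},\qquad A^+=A\cup\{x+1\},\qquad A^\pm=A^-\cup A^+,\\
A^\to=A^+\setminus x,\qquad A^\circ=A^\pm\setminus x.
\end{gather*}
These five maps are bijections onto the sets ending with $11$, $011$, $111$, $001$ and $101$ respectively.

\subsection{Upper bound}

Fix a large $\ell$. Let $w:\{2,3,\dots\}\to\rr$ grow linearly from $w(2)=-1/4$ to $w(\ell)=0$, and vanish afterwards. We define the position $Z$ of the right front of a set of large diameter. If $A\in\mathcal A$ and its two last points are at distance $r$, then
\[
Z(A)=\max A+w(r),\qquad Z(A^+)=\tfrac12\big(Z(A)+Z(A^\to)\big),\qquad Z(A^\pm)=\max A+\tfrac12.
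\]
Let $\gamma=-\frac12\log p$, let $\zeta\ne0$ be a smooth function supported in $(1,2)$, and take
\[
\psi(A)=\zeta(\diam A/L)\,e^{-\gamma(Z(A)+Z(-A))}.
\]
Under the weights $\theta^{|A|-1}$, the classes of diameter $n$ have total weight $\theta p^{1-n}=\theta p\,e^{2\gamma n}$, and the inner sites belong to $A$ independently with probability $q$. The terms of $\cE(\psi)$ in which $x$ is far from both ends of $A$ vanish. As $L\to\infty$ with $q$ fixed, the two ends decouple and the variation of the cutoff disappears, so
\[
\Lambda\le\frac2{\ee\,e^{-2\gamma Z(B)}}\,\ee\Big[e^{-2\gamma Z(B)}\sum_{x\in B\text{ not isolated}}\ \sum_{S\subseteq N_x}\pi_S\big(1-e^{-\gamma\,\Delta Z}\big)^2\Big].
\]
Here $B$ contains $0$ and each negative integer independently with probability $q$, and $\Delta Z=Z((B\setminus N_x)\cup S)-Z(B)$. The weights are $\pi_\emptyset=1$, and $\pi_S=\theta^{|S|}/2$ for $S\ne\emptyset$.

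Since $Z(B)$ is bounded and vanishes with probability $1-O_\ell(q)$, the denominator is $1+O_\ell(q^2)$. The numerator depends only on $B\cap[-2\ell,0]$. Up to $O_\ell(\gamma^2q^3)$, it consists of the following contributions.
\begin{enumerate}
\item $B=A^+$, $x\in\{-1,0\}$ and $S=\emptyset$. The last two points of $A$ are at distance $r\ge2$ with probability $q^2p^{r-1}$, and $\Delta Z=\pm\frac12(1+w(r+1)-w(r))$, once with each sign. The increments of $w$ add up to $1/4$, so we get $\frac12\gamma^2e^\gamma\big(qp+\frac12q^2+O(q^2/\ell)\big)=\gamma^2\big(\frac12q+O(q^2/\ell)\big)$.
\item $B\cap[-2\ell,0]=\{-2,-1,0\}$ and $S=\emptyset$. The three values of $\Delta Z$ are $\frac14,-\frac12,\frac14$, giving $\frac38\gamma^2q^2$.
\item $B\cap[-2\ell,0]=\{-r-1,-r,0\}$ with $r\ge2$, and $S=\emptyset$. Here $\Delta Z=O(1/\ell)$, giving $O(\gamma^2q^2/\ell)$ in total.
\item $B\cap[-2\ell,0]=\{-1,0\}$ and $|S|=1$. Two terms shift the pair by $\pm1$, giving $\gamma^2q^2$.
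\end{enumerate}
Hence $\Lambda\le\gamma^2q\big(1+\frac{11}4q+O(q/\ell)+O_\ell(q^2)\big)$. Since $\gamma^2q=\frac14\theta^3(1-2q+O(q^2))$ and $\ell$ is arbitrary, this is the upper bound in \eqref{eq:onegoal}.

\subsection{Lower bound}

By the upper bound, it is enough to consider $\psi$ with $\cW(\psi)=1$ and $\cE(\psi)\le q^3$. Let $s=\psi(\{0\})^2$. For a word $\mathsf w$, let $\nu(\mathsf w)$ be the contribution to $\cW(\psi)$ of the sets ending with $\mathsf w$. Write $\sm[\,\cdot\,]=\sum^*_{A\in\mathcal A}\theta^{|A|-1}(\cdot)$.

The bound on $\cJ(\psi)$ implies that $\sm[(\psi(A^-)-\psi(A))^2]\le q^2$, and that $\sm[(\psi(A^\pm)-\psi(A))^2]$ and $\sm[(\psi(A^\pm)-\psi(A^\circ))^2]$ are at most $q$. Since $\nu(01)+\nu(11)=1$, the triangle inequality gives
\begin{equation}\label{eq:words}
\nu(01)=1-q+O(q^2),\qquad\nu(111)=q^2(1+o(1)),\qquad t:=\nu(101)/\theta=1+o(1).
\end{equation}
We now estimate three groups of terms of $\cE(\psi)$.

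\emph{Jumps.} Consider the terms of $\cJ$ given by the last two points of $A^+$, where $A\in\mathcal A$ is not a singleton. With $\sm'$ denoting the sum $\sm$ without the singleton, they add up to at least $\frac\theta2\sm'[(\psi(A)-\psi(A^\to))^2]$. We have $\sm'[\psi(A)^2-\psi(A^\to)^2]=\nu(101)$, and
\[
\sm'[(\psi(A)+\psi(A^\to))^2]\le2\nu(01)+2\nu(001)-4s=4\big(1-s-\tfrac32q+o(q)\big).
\]
By the Cauchy-Schwarz inequality, this group contributes at least
\begin{equation}\label{eq:jumps}
\frac{\theta^3}8t^2\big(1+s+\tfrac32q-o(q)\big)\ge\frac{\theta^3}8\big(2t-1+\tfrac12s+\tfrac32q-o(q)\big).
\end{equation}

\emph{Shifts of a pair.} The terms of $\cJ'$ that exchange $A^-$ and $A^+$, with $x=\max A$, add up to $\theta^2\sm[(\psi(A^-)-\psi(A^+))^2]$. We have $\sm[\psi(A^-)^2-\psi(A^+)^2]=\nu(111)/\theta$ and $\sm[(\psi(A^-)+\psi(A^+))^2]\le4\nu(11)/\theta=4+o(1)$. So this group contributes at least
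\begin{equation}\label{eq:shifts}
\frac{\theta^3}8\big(2q-o(q)\big).
\end{equation}

\emph{Branching.} Consider the terms of $\cJ$ given by the last three points of $A^\pm$. Call $A$ \emph{exceptional} if it is a singleton or ends with $101$. For exceptional $A$ we keep only the terms of the last two points, with half their weight. Let $\beta_1^2$ and $\beta_2^2$ be the parts of $\sm[(\psi(A)-\psi(A^\circ))^2]$ coming from non-exceptional and from exceptional sets. Minimizing over $\psi(A^\pm)$ shows that this group contributes at least
\begin{equation}\label{eq:branch}
\tfrac23\theta^2\beta_1^2+\tfrac14\theta^2\beta_2^2.
\end{equation}
By \eqref{eq:words}, the exceptional sets contribute at most $s+2q$ to $\cW(\psi)$. Hence
\[
t=\sm[\psi(A^\circ)^2]\ge1-q-O(q^2)-2\beta_1-2\beta_2\sqrt{s+2q}.
\]

The sum of \eqref{eq:jumps}, \eqref{eq:shifts} and \eqref{eq:branch} is therefore at least
\[
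\frac{\theta^3}8\Big[1+\frac32q+\frac s2+\Big(\frac{16\beta_1^2}{3\theta}-4\beta_1\Big)+\Big(\frac{2\beta_2^2}\theta-4\beta_2\sqrt{s+2q}\Big)-o(q)\Big].
\]
The two inner brackets are at least $-\frac34\theta$ and $-2\theta(s+2q)$. So the three groups contribute at least $\frac18\theta^3(1+\frac34q-o(q))$.

The same bound holds for the mirror images of these groups, at the left end of the set. A term of $\cJ$ can be used at both ends only if its set is an interval of at least three points. Then $A$ is exceptional, and each end uses at most half of the term. A term of $\cJ'$ can be used at both ends only if $A$ is a singleton, and then it vanishes. We may thus add the two bounds, which gives the lower bound in \eqref{eq:onegoal}.\qed

\begin{thebibliography}{99}

\bibitem{BOSS} M.~Brooks, J.~Oldenburg, D.~Saint Aubin, and B.~Schlein, \emph{Third order upper bound for the ground state energy of the dilute Bose gas}, arXiv:2506.04153 (2025).

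\bibitem{CMRT} N.~Cancrini, F.~Martinelli, C.~Roberto, and C.~Toninelli, \emph{Kinetically constrained spin models}, Probab. Theory Related Fields \textbf{140} (2008), 459--504.

\bibitem{FS} S.~Fournais and J.~P. Solovej, \emph{The energy of dilute Bose gases}, Ann. of Math. \textbf{192} (2020), 893--976.

\bibitem{GM} M.~G{\l}uchowski and G.~Menz, \emph{Ergodicity without monotonicity: patch-positive spin systems}, arXiv:2611.17861 (2026).

\bibitem{HMT} I.~Hartarsky, F.~Martinelli, and C.~Toninelli, \emph{Coalescing and branching simple symmetric exclusion process}, arXiv:2006.01426 (2020).

\bibitem{HT} I.~Hartarsky and C.~Toninelli, \emph{Kinetically constrained models}, arXiv:2412.13634 (2024).

\bibitem{JMS} R.~L. Jack, P.~Mayer, and P.~Sollich, \emph{Mappings between reaction-diffusion and kinetically constrained systems: $A+A\leftrightarrow A$ and the FA model have upper critical dimension $d_c=2$}, J. Stat. Mech. (2006), P03006.

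\bibitem{LHY} T.~D. Lee, K.~Huang, and C.~N. Yang, \emph{Eigenvalues and eigenfunctions of a Bose system of hard spheres and its low-temperature properties}, Phys. Rev. \textbf{106} (1957), 1135--1145.

\bibitem{MST} F.~Martinelli, A.~Shapira, and C.~Toninelli, \emph{Long time behaviour of one facilitated kinetically constrained models: results and open problems}, arXiv:2510.20461 (2025).

\bibitem{Sh} A.~Shapira, \emph{A note on the Fredrickson-Andersen one spin facilitated model in stationarity}, arXiv:2005.13327 (2020).

\bibitem{STM} G.~V. Skorniakov and K.~A. Ter-Martirosian, \emph{Three body problem for short range forces. I. Scattering of low energy neutrons by deuterons}, Sov. Phys. JETP \textbf{4} (1957), 648--661.

\bibitem{SL} A.~Sudbury and P.~Lloyd, \emph{Quantum operators in classical probability theory. II. The concept of duality in interacting particle systems}, Ann. Probab. \textbf{23} (1995), 1816--1830.

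\bibitem{Wu} T.~T. Wu, \emph{Ground state of a Bose system of hard spheres}, Phys. Rev. \textbf{115} (1959), 1390--1404.

\end{thebibliography}

\end{document}
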